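\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}
\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}
\newtheorem{intcoro}[intthm]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\n}{\mathfrak n}
\newcommand{\ol}{\overline}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\gr}{\mathrm{gr}}

\title{Homotheties in \'etale cohomology}
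\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Conjectures of Lang and Serre predict that the adelic Galois image on the cohomology of a smooth projective variety over a number field contains an open subgroup of the weight homotheties. For Abelian varieties, Serre obtained in 1986 the $c$-th powers of all homotheties, with $c$ depending on the variety. We prove the prediction up to $60$-th powers for every smooth projective variety. We prove it in full for a class of varieties with monodromy of type $A$. No form of the Tate, Mumford--Tate or semisimplicity conjecture is assumed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and previous work}

Let $X$ be a smooth projective geometrically connected variety over a finitely generated field $K$ of characteristic zero. For a prime $\ell$ put
$$H_\ell(X):=\bigoplus_i H^i(X_{\ol K},\Q_\ell).$$
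Let $\Gamma_{X,\ell}$ be the image of the absolute Galois group $\Gal(K)$ in $\GL(H_\ell(X))$, and let $\Gamma_X$ be its image in $\prod_\ell\GL(H_\ell(X))$. For $a\in\Z_\ell^\times$, the {\bf weight homothety} $w(a)$ is the automorphism of $H_\ell(X)$ that multiplies $H^i$ by $a^i$. For $a\in\hat\Z^\times$ we define $w(a)$ componentwise.

\begin{conj}[Lang, Serre]\label{conj}
There is an open subgroup $U$ of $\hat\Z^\times$ with $w(U)\subset\Gamma_X$.
\end{conj}

For Abelian varieties this is known as Lang's conjecture \cite{Wi}, and it has its origin in \cite{La}. The general statement belongs to Serre's conjectural description of adelic Galois images \cite[\S\S10--11]{S3}. One prime at a time, it follows from Bogomolov's algebraicity theorem for Hodge--Tate representations and the Weil conjectures.

\begin{thm}{\bf (Bogomolov \cite{Bo}, see also \cite[no.~133]{S2})}\label{bog}
If $K$ is a number field, then for every $\ell$ the group $\Gamma_{X,\ell}$ contains $w(U_\ell)$ for an open subgroup $U_\ell$ of $\Z_\ell^\times$.
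\end{thm}

The problem is thus the behaviour for large $\ell$. For Abelian varieties the following is known.

\begin{thm}\label{known}
Let $X$ be an Abelian variety over a number field $K$.
\begin{enumerate}
\item[(a)] {\bf (Serre \cite[nos.~136, 138]{S2})} There is an integer $c\ge1$, depending on $X/K$, with $w(a^c)\in\Gamma_X$ for all $a\in\hat\Z^\times$.
\item[(b)] {\bf (Zywina \cite[Theorem 1.2]{Zy})} For large $\ell$, the index of $w^{-1}(\Gamma_{X,\ell})$ in $\Z_\ell^\times$ is bounded in terms of $\dim X$.
\item[(c)] {\bf (Wintenberger \cite{Wi})} Conjecture \ref{conj} holds if $X$ satisfies the Mumford--Tate conjecture, and if $\dim X\le4$.
\end{enumerate}
\end{thm}

These results rest on Faltings' theorems, whose analogues in higher degree are open. For general $X$ there are large image theorems of Larsen \cite{Lar}, Hui \cite{H2} and Hui--Larsen \cite{HL}. They describe the image up to a finite group which involves the fundamental group of the derived monodromy group, and the resulting bounds grow with the Betti numbers. Conjecture \ref{conj} requires the homotheties to vanish in this finite group. Wintenberger achieves this by writing the weight as the sum of a Hodge cocharacter and its complex conjugate. For that he has to compare the monodromy group with the Mumford--Tate group.

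\subsection{Main results}

Our first result replaces the constants of Theorem \ref{known} by an absolute one, and it applies to all varieties.

\begin{intthm}\label{thmA} (Theorem \ref{main})
Let $X$ be a smooth projective geometrically connected variety over a finitely generated field of characteristic zero.
\begin{enumerate}
\item[(a)] For all but finitely many $\ell$ we have $w(a^{60})\in\Gamma_{X,\ell}$ for every $a\in\Z_\ell^\times$.
\item[(b)] There is an open subgroup $U$ of $\hat\Z^\times$ with $w(a^{60})\in\Gamma_X$ for every $a\in U$.
\end{enumerate}
\end{intthm}

We do not prove Conjecture \ref{conj} in general: at each large prime a cyclic group of order dividing $60$ is left over. The number $60$ comes from the root system $E_8$, and it can often be lowered. Fix a prime $\ell_1$, and let $G_X$ be the identity component of the Zariski closure of the Galois image on the semisimplification of $H_{\ell_1}(X)$. Consider the set of weights on $H_{\ell_1}(X)^{\mathrm{ss}}$ of a maximal torus of $G_X^\der$. Let $W_X$ be the group generated by all reflections of the $\Q$-span of this set which preserve it. It is a finite Weyl group and contains the Weyl group of $G_X$.

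\begin{intthm}\label{thmB} (Theorem \ref{main})
Suppose that $K$ is a number field.
\begin{enumerate}
\item[(a)] If every irreducible factor of $W_X$ has type $A_m$ with $m\ge2$, then Conjecture \ref{conj} holds for $X$.
\item[(b)] If $W_X$ has no factor of exceptional type, then Theorem \ref{thmA} holds with $2$ in place of $60$.
\end{enumerate}
\end{intthm}

\begin{intcoro} (Corollary \ref{typeA})
Suppose that $K$ is a number field and that, for one prime $\ell_1$, every geometric simple factor of $G_X$ has type $A_m$ with $m=6$ or $m\ge9$. Then Conjecture \ref{conj} holds for $X$.
\end{intcoro}

The two factors of $\Z_\ell^\times=\F_\ell^\times\times(1+\ell\Z_\ell)$ are treated separately.

For $\F_\ell^\times$ we prove a reciprocity law (Proposition \ref{recip}). Let $v=(\pi)$ be a principal prime of $K$. Modulo coroots, the $N$-th roots of the Frobenius element at $v$ turn out to be governed by the $N$-th roots of the conjugates of $\pi$. This is a statement about algebraic numbers, so complex conjugation acts on it. The relation $\alpha\ol\alpha=p^k$ for Weil numbers then takes the place of Hodge symmetry. The comparison of different $\ell$ through one Frobenius torus is due to Serre \cite[no.~133]{S2} and Larsen--Pink \cite{LP1}. The passage from congruences to inclusions of Kummer fields follows Corrales-Rodrig\'a\~nez--Schoof \cite{CS} and Khare \cite{Kh}. We also use Hui's algebraic envelopes \cite{H2}.

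For $1+\ell\Z_\ell$ we prove a local statement on the image of inertia in the Fontaine--Laffaille range (Proposition \ref{local}). It is an integral counterpart of Sen's theorem \cite{Sen}, and it lifts the tame inertia tori of Serre \cite[no.~137]{S2}. This step is the reason that semisimplicity is not needed.

\subsection{An application}

For open or singular varieties the homotheties are replaced by a grading.

\begin{intcoro} (Corollary \ref{mixed})
Let $X$ be a separated scheme of finite type over $K$. For large $\ell$ there is a splitting $\bigoplus_jU_j$ of the weight filtration of $\bigoplus_iH^i_c(X_{\ol K},\Q_\ell)$ such that, for every $a\in\Z_\ell^\times$, some element of $\Gal(K)$ acts on each $U_j$ by $a^{60j}$.
\end{intcoro}

\subsection{Notation and conventions}

Number fields are subfields of $\ol\Q\subset\mathbb C$, and $\iota\in\Gal(\Q)$ is complex conjugation. For a place $\lambda$ of $\ol\Q$ above $\ell$ we identify the residue field with $\ol\F_\ell$, and $F_\lambda\in\Gal(\Q)$ denotes an arithmetic Frobenius element. In the Galois representations we use geometric Frobenius elements. Densities are Dirichlet densities. ``Large $\ell$'' means all $\ell$ outside a finite set, and ``bounded'' means bounded independently of $\ell$. Character and cocharacter lattices $X^*(T)$, $X_*(T)$ are written additively. Root systems may be non-reduced.

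\section{Preliminaries on monodromy groups}\label{prelim}

Let $Z$ be a smooth projective geometrically connected variety over a number field $K$. Let $k\ge1$ be such that $V_\ell:=H^k(Z_{\ol K},\Q_\ell)$ has dimension $n\ge1$, and let $\Gamma_\ell\subset\GL(V_\ell)$ be the Galois image. Choose a stable lattice $M_\ell\subset V_\ell$ and a composition series of the Galois module $M_\ell/\ell M_\ell$. Let $\ol V_\ell$ be the associated graded module, $\ol\rho_\ell$ the representation on it and $\ol\Gamma_\ell$ its image. The kernel of $\Gamma_\ell\to\ol\Gamma_\ell$ is pro-$\ell$.

Fix a prime $\ell_1$, and let $G$ be the Zariski closure of the Galois image on $V_{\ell_1}^{\mathrm{ss}}\otimes\ol\Q_{\ell_1}$. We assume the following condition, which will be arranged in the proof of Theorem \ref{main}.

\begin{enumerate}
\item[(CM)] There are an Abelian variety $B/K$ of CM type and an integer $j$ such that $V^0_\ell:=H^1(B_{\ol K},\Q_\ell)(-j)$ is a direct summand of $V_\ell$ for all $\ell$, and the characters of $G^\circ$ occurring in $V^0_{\ell_1}$ span $X^*(G^\circ)\otimes\Q$.
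\end{enumerate}

Enlarging $K$ only shrinks the Galois images, so we are free to do so.

\begin{fact}\label{facts}
After replacing $K$ by a finite extension, the following hold.
\begin{enumerate}
\item[(a)] The field $K$ is Galois over $\Q$ and totally imaginary, $G$ is connected, and the Galois action on each $V^0_\ell$ is abelian.
\item[(b)] For every $\ell$, the inertia groups at all finite places not above $\ell$ act unipotently on $V_\ell$ \cite[Proposition 6.3.2]{Be}.
\item[(c)] For large $\ell$ there is a connected reductive $\F_\ell$-subgroup $\ol G_\ell$ of $\GL(\ol V_\ell)$ such that $\ol\Gamma_\ell$ is a subgroup of bounded index in $\ol G_\ell(\F_\ell)$. Only finitely many formal characters occur among the $\ol G_\ell$. The derived group $\ol G_\ell^\der$ is Nori's group, generated by the groups $t\mapsto\exp(t\log g)$ with $g\in\ol\Gamma_\ell$ of order $\ell$. It has the same rank as $G^\der$. See \cite[Theorem A, Theorem 2.0.5 and \S2.5]{H2} and \cite[Theorem 3.19]{H1}.
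\item[(d)] There is a set $\mathcal V$ of places $v\nmid\ell_1$ of good reduction, of density one, such that the semisimple part of the Frobenius element at $v\in\mathcal V$ generates a Zariski dense subgroup of a maximal torus of $G$. See \cite[no.~133]{S2} and \cite[Theorem 1.2]{LP2}.
\end{enumerate}
\end{fact}

We fix such a field $K$. By (c) we can also fix an integer $N\ge1$ such that
\begin{equation}\label{eqN}
g^N\in\ol\Gamma_\ell\quad\text{for all large $\ell$ and all } g\in\ol G_\ell(\F_\ell).
\end{equation}

\begin{defi}
A {\bf marked lattice} is a free abelian group $\X$, together with a multiset of $n$ generators, called weights, and a subspace $\X^0$ of $\X\otimes\Q$.
\end{defi}

There are three examples. From now on $\X$ is the character group of a maximal torus of $G$, with its weights on $V_{\ell_1}^{\mathrm{ss}}$ and with $\X^0$ the annihilator of the coroots. In the same way $X^*(T)$ is a marked lattice for every maximal torus $T$ of $\ol G_\ell$. Finally, let $v\in\mathcal V$ and let $\alpha_1,\dots,\alpha_n\in\ol\Q^\times$ be the Frobenius eigenvalues at $v$. The group $\Phi_v$ which they generate is marked by the $\alpha_i$ and by the span $\Phi_v^0$ of the eigenvalues on $V^0_\ell$. We write $\Phi_v$ additively, and $[x]\in\ol\Q^\times$ is the number corresponding to $x\in\Phi_v$.

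By (CM) and Fact \ref{facts}(d), $\Phi_v$ is isomorphic to $\X$ as a marked lattice. The group $\Gal(\Q)$ acts on $\Phi_v$ by automorphisms of marked lattices. Put $\Y:=\Hom(\X,\Z)$. All $\alpha_i$ have the same absolute value, which is $>1$. So there is an element $\eta\in\Y$ taking the value $1$ on every weight.

Choose a finite set $\mathcal B\subset\Z^n$, stable under permutation of the coordinates, which contains the differences of the standard basis vectors. By Fact \ref{facts}(c) we may require that it also contains generators of the lattice of relations among the weights of $G$, and of every $\ol G_\ell$.

\begin{defi}
A place $v\in\mathcal V$ is {\bf $\ell$-regular} if $v\nmid\ell$ and if, for every $b\in\mathcal B$, the number $\prod_i\alpha_i^{b_i}-1$ is either zero or a unit at a place $\lambda\mid\ell$. For $v\in\mathcal V$ not above $\ell$, we let $\gamma_{v,\ell}\in\ol\Gamma_\ell$ be the semisimple part of the image of a Frobenius element at $v$.
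\end{defi}

Regularity does not depend on $\lambda$, because $\Gal(\Q)$ permutes the $\alpha_i$. A fixed $v\in\mathcal V$ is $\ell$-regular for all large $\ell$.

\begin{lemm}\label{regular}
For large $\ell$ the following hold.
\begin{enumerate}
\item[(a)] Let $v$ be $\ell$-regular, let $\lambda\mid\ell$, and let $T$ be a maximal $\F_\ell$-torus of $\ol G_\ell$ containing $\gamma_{v,\ell}$. There is an isomorphism of marked lattices $X^*(T)\cong\Phi_v$ under which $x(\gamma_{v,\ell})\equiv[x]\bmod\lambda$. It carries the Frobenius action on $X^*(T)$ to the action of $F_\lambda$.
\item[(b)] The places in $\mathcal V$ that are not $\ell$-regular have upper density $O(1/\ell)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $r$ and $r_\ell$ be the ranks of $G$ and $\ol G_\ell$. Let $v\in\mathcal V$ with $v\nmid\ell$, and let $T\ni\gamma_{v,\ell}$. Number the weights $x_i$ of $T$ so that $x_i(\gamma_{v,\ell})\equiv\alpha_i\bmod\lambda$. Let $R_T,R_v\subset\Z^n$ be the lattices of relations among the $x_i$ and among the $\alpha_i$. Both are saturated and generated by elements of $\mathcal B$. If $v$ is $\ell$-regular, then $R_T\subset R_v$. Applying this to one fixed $v$ gives $r_\ell\ge r$.

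Call an element of $\ol G_\ell(\F_\ell)$ generic if it lies in a maximal $\F_\ell$-torus $T$ and the values of the weights on it satisfy no relation in $\mathcal B\setminus R_T$. Roots are differences of weights, so a generic element lies in only one maximal torus. The non-generic points of $T(\F_\ell)$ lie in a bounded number of proper $\F_\ell$-subgroups of $T$, each cut out by elements of $\mathcal B$. These subgroups have a bounded number of components, so they contain $O(\ell^{r_\ell-1})$ rational points. There are $\ell^{\dim\ol G_\ell-r_\ell}$ maximal $\F_\ell$-tori \cite[14.16]{St}, each with at least $(\ell-1)^{r_\ell}$ rational points, and $\#\ol G_\ell(\F_\ell)\le(\ell+1)^{\dim\ol G_\ell}$. Hence the proportion of non-generic elements is $O(1/\ell)$ in $\ol G_\ell(\F_\ell)$, and therefore also in $\ol\Gamma_\ell$.

By Chebotarev's theorem, $\gamma_{v,\ell}$ is generic for all $v\in\mathcal V$ outside a set of upper density $O(1/\ell)$. For such $v$ we have $R_v\subset R_T$. Thus $r_\ell=r$, and each of the two inclusions between $R_T$ and $R_v$ forces equality. In particular, $v$ is $\ell$-regular whenever $\gamma_{v,\ell}$ is generic. This proves (b).

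Let $v$ be $\ell$-regular. Since $R_T=R_v$, the assignment $x_i\mapsto\alpha_i$ defines an isomorphism $X^*(T)\cong\Phi_v$. Distinct eigenvalues stay distinct modulo $\lambda$, and both Frobenius actions raise their reductions to the $\ell$-th power. So the isomorphism is equivariant.

It remains to compare the marked subspaces. The summand $\ol V^0_\ell$ of $\ol V_\ell$ coming from $V_\ell^0$ is semisimple and abelian. So elements of order $\ell$ act trivially on it, and hence so does $\ol G_\ell^\der$. The weights of $T$ on the fixed space of $\ol G^\der_\ell$ annihilate the coroots. Therefore $\Phi_v^0$ is contained in the annihilator of the coroots. The dimensions agree by Fact \ref{facts}(c).
\end{proof}

It is not known that the root system of $\ol G_\ell$ is independent of $\ell$. We therefore introduce one root system containing all of them. Let $\mathcal A$ be the automorphism group of the marked lattice $\X$. It is finite.

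\begin{defi}
Let $\Delta$ be the set of $y\in\Y$ which annihilate $\X^0$ and for which there is $x\in\X$ such that $\langle x,y\rangle=2$ and the reflection $z\mapsto z-\langle z,y\rangle x$ lies in $\mathcal A$. Put
$$\Y':=\Z\Delta+N\Y,\qquad \X':=\{x\in\X\otimes\Q:\langle x,\Y'\rangle\subset\Z\}.$$
\end{defi}

The set $\Delta$ is finite and $\mathcal A$-stable, and it contains the coroots of $G$. So it is a root system in the annihilator of $\X^0$. We have $\X\subset\X'\subset\frac1N\X$. The objects $\eta$, $\Delta$, $\Y'$, $\X'$ are $\mathcal A$-invariant, so they are defined for every marked lattice isomorphic to $\X$. In particular we obtain a $\Gal(\Q)$-module $\Phi'_v\supset\Phi_v$. By Lemma \ref{regular}(a) they are also defined for each maximal torus of $\ol G_\ell$, when $\ell$ is large. The coroots of such a torus form a subset of $\Delta$ spanning $\Q\Delta$.

Let $c=c(\Delta)$ be the least common multiple of the following numbers, taken over the irreducible components of $\Delta$.
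$$\begin{array}{c|c|c|c|c}
A_m& B_m,\ C_m,\ D_m,\ BC_m& G_2,\ E_6& F_4,\ E_7& E_8\\ \hline
1&2&6&12&60
\end{array}$$
The next lemma is the argument of Borel and de Siebenthal \cite{BdS}.

\begin{lemm}\label{bds}
If a subset $R\subset\Delta$ spans $\Q\Delta$, then $c\,\Z\Delta\subset\Z R$.
\end{lemm}

\begin{proof}
We may assume $\Delta$ irreducible. Let $t\in\Hom(\Z\Delta,\mathbb R)$ be integral on $R$. By duality it suffices to show that $ct$ is integral on $\Delta$. As $R$ spans, $t$ is a vertex of the arrangement of the hyperplanes $\{y=m\}$ with $y\in\Delta$ and $m\in\Z$. Suppose $\Delta$ is reduced. Then $t$ is conjugate under the affine Weyl group to $0$ or to some $\varpi_i/n_i$, where $(\varpi_i)$ is the basis dual to the simple roots and the $n_i$ are the coefficients of the highest root \cite[VI, \S2.2]{Bou}. Each $n_i$ divides $c$, which gives the claim. For $BC_m$ the arrangement is that of $C_m$, and all coordinates of its vertices lie in $\frac12\Z$.
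\end{proof}

Let $\ol G_\ell^{\mathrm{sc}}$ be the simply connected cover of $\ol G_\ell^\der$, and let $\ol G_\ell^+$ be the image of $\ol G_\ell^{\mathrm{sc}}(\F_\ell)$ in $\ol G_\ell(\F_\ell)$. For a maximal $\F_\ell$-torus $T$ of $\ol G_\ell$, let $T'\to T$ be the isogeny of $\F_\ell$-tori corresponding to $\Y'\subset\Y$. Let $D(T)\subset T(\F_\ell)$ be the image of $T'(\F_\ell)$.

\begin{lemm}\label{tori}
For large $\ell$ the following hold.
\begin{enumerate}
\item[(a)] The group $\ol G_\ell(\F_\ell)/\ol G_\ell^+$ is abelian of order prime to $\ell$. An element of $T(\F_\ell)$ whose image in this group is an $N$-th power lies in $D(T)$.
\item[(b)] We have $t^c\in\ol\Gamma_\ell$ for all $t\in D(T)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $R$ be the set of coroots of $T$, and let $T^{\mathrm{sc}}\subset\ol G_\ell^{\mathrm{sc}}$ be the preimage of $T$, so that $X_*(T^{\mathrm{sc}})=\Z R$. Let $T^+$ be the image of $T^{\mathrm{sc}}(\F_\ell)$. Then $T(\F_\ell)/T^+\cong\ol G_\ell(\F_\ell)/\ol G_\ell^+$ by \cite[Proposition 1.23]{DL}.

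Let $T''\to T$ be the isogeny with $X_*(T'')=\Y'':=\Z R+N\Y$. The natural map $T^{\mathrm{sc}}\times T\to T''$ is surjective on cocharacters. Its kernel is therefore a torus, and by Lang's theorem it is surjective on $\F_\ell$-points. So the image of $T''(\F_\ell)$ in $T(\F_\ell)$ is $T^+\cdot T(\F_\ell)^N$. Since $\Y''\subset\Y'$, this proves (a).

By Lemma \ref{bds} we have $c\Y'\subset\Y''$. Hence $t^c\in T^+\cdot T(\F_\ell)^N$ for $t\in D(T)$. The group $\ol G_\ell^+$ is generated by elements of $\ell$-power order \cite[12.4]{St}. As $\ell\nmid N$, \eqref{eqN} shows that $\ol\Gamma_\ell$ contains both $\ol G_\ell^+$ and $T(\F_\ell)^N$. This proves (b).
\end{proof}

\begin{lemm}\label{fieldE}
There is a finite Galois extension $E/\Q$, containing $K$ and $\mu_N$, such that $\Gal(E)$ acts trivially on $\Phi'_v/\Phi_v$ for every $v\in\mathcal V$.
\end{lemm}

\begin{proof}
Let $v_1,v_2\in\mathcal V$, and let $\ell$ be so large that both are $\ell$-regular. Choose tori $T_1,T_2$ for them as in Lemma \ref{regular}(a). These are conjugate over $\ol\F_\ell$. The resulting isomorphism of marked lattices respects the Frobenius actions up to an element of the Weyl group of $\ol G_\ell$. That group acts trivially on $\Y/\Z\Delta$, hence on $\Y/\Y'$ and on its dual $\X'/\X$. So $F_\lambda$ acts trivially on $\Phi'_{v_1}/\Phi_{v_1}$ if and only if it acts trivially on $\Phi'_{v_2}/\Phi_{v_2}$. By Chebotarev's theorem the kernel of the action of $\Gal(\Q)$ on $\Phi'_v/\Phi_v$ does not depend on $v$.
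\end{proof}

\section{A reciprocity law for Frobenius elements}

The setting is that of Section \ref{prelim}. Put $\Sigma:=\Gal(K/\Q)$. A {\bf principal pair} $(v,\pi)$ consists of a place $v\in\mathcal V$ whose norm is a prime $p$ unramified in $E$, and a generator $\pi$ of the prime ideal $v$. Then $p$ splits completely in $K$. Since $K$ is totally imaginary, $\prod_{\sigma\in\Sigma}\sigma\pi=p$.

To a principal pair we attach two finite sets with an action of $\Gal(\Q)$:
\begin{align*}
\Pi&:=\{(u_\sigma)\in(\ol\Q^\times)^\Sigma: u_\sigma^N=\sigma\pi\}, & (gu)_\sigma&:=g(u_{g^{-1}\sigma}),\\
P&:=\{f\in\Hom(\Phi'_v,\ol\Q^\times): f(x)=[x]\text{ for }x\in\Phi_v\}, & (gf)(x)&:=g(f(g^{-1}x)).
\end{align*}
They are torsors under the Galois modules $\mu_N^\Sigma$ and $\Hom(\Phi'_v/\Phi_v,\mu_N)$.

\begin{rema}\label{reduce}
Let $\ell$ be large, let $v$ be $\ell$-regular, and choose $\lambda$ and $T$ as in Lemma \ref{regular}(a). Let $S$ be the $\F_\ell$-torus with $S(\F_\ell)=(O_K/\ell)^\times$ and $S(\ol\F_\ell)=(\ol\F_\ell^\times)^\Sigma$. Reduction modulo $\lambda$ identifies $\Pi$ with the set of $N$-th roots of $\pi$ in $S(\ol\F_\ell)$. It identifies $P$ with the fibre of $T'(\ol\F_\ell)\to T(\ol\F_\ell)$ over $\gamma_{v,\ell}$. In both cases $F_\lambda$ becomes the Frobenius action.
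\end{rema}

\begin{lemm}\label{fixed}
If $g\in\Gal(\Q)$ has a fixed point in $\Pi$, then it has a fixed point in $P$.
\end{lemm}

\begin{proof}
By Chebotarev's theorem we may assume that $g=F_\lambda$, where $\ell$ is large and $v$ is $\ell$-regular. By Remark \ref{reduce}, $\pi$ is an $N$-th power in $(O_K/\ell)^\times$. So the class of $v$ is an $N$-th power in the ray class group of $K$ modulo $\ell$.

The homomorphism $\Gal(K)\to\ol G_\ell(\F_\ell)/\ol G^+_\ell$ has abelian image of order prime to $\ell$. It is thus tame above $\ell$, and by Fact \ref{facts}(a),(b) it is unramified at all other places. Hence it factors through that ray class group, and the image of $\gamma_{v,\ell}$ is an $N$-th power. By Lemma \ref{tori}(a) we have $\gamma_{v,\ell}\in D(T)$. By Remark \ref{reduce} this says that $F_\lambda$ has a fixed point in $P$.
\end{proof}

For $\zeta\in\mu_N$, let $e(\zeta)\in\mu_N^\Sigma$ have the entry $\zeta$ at the two elements $1$ and $\iota|_K$ of $\Sigma$, and the entry $1$ elsewhere. Put $\eta':=N\eta\in\Y'$, and let $\eta'(\zeta)\in\Hom(\Phi'_v/\Phi_v,\mu_N)$ be the map $x\mapsto\zeta^{\langle x,\eta'\rangle}$.

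\begin{prop}\label{recip}
Let $(v,\pi)$ be a principal pair, $g\in\Gal(\Q)$ and $\zeta\in\mu_N$. If $gu=e(\zeta)u$ for some $u\in\Pi$, then $gf=\eta'(\zeta)^kf$ for some $f\in P$.
\end{prop}

\begin{proof}
By Lemma \ref{fieldE}, $\Gal(E)$ acts on $\Pi$ and $P$ by translations. This gives homomorphisms
$$\kappa:\Gal(E)\to\mu_N^\Sigma,\qquad\xi:\Gal(E)\to\Hom(\Phi'_v/\Phi_v,\mu_N).$$
They are equivariant for $\Gal(\Q)$, which acts on $\Gal(E)$ by conjugation. The $\sigma\pi$ generate distinct prime ideals, all unramified in $E$. So $\kappa$ is surjective by Kummer theory. Lemma \ref{fixed} gives $\ker\kappa\subset\ker\xi$. Hence $\xi=\theta\circ\kappa$ for a $\Gal(\Q)$-equivariant homomorphism $\theta$.

We compute $\theta(e(\zeta))$. Let $z\in\mu_N^\Sigma$ have the entry $\zeta$ at $1\in\Sigma$ and the entry $1$ elsewhere. As $\iota$ inverts $\mu_N$, we have $e(\zeta)=z\cdot(\iota z)^{-1}$. By equivariance,
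$$\theta(e(\zeta))(x)=\theta(z)(x+\iota x)\qquad(x\in\Phi'_v).$$
Every eigenvalue $\alpha$ satisfies $\alpha\ol\alpha=p^k$. Therefore $[N(x+\iota x)]=p^{km}$, where $m=\langle x,\eta'\rangle$. In particular $x+\iota x$ is fixed by $\Gal(\Q)$, and for $f\in P$ the number $\beta:=f(x+\iota x)$ is an $N$-th root of $p^{km}$.

Choose $\tau_0\in\Gal(E)$ with $\kappa(\tau_0)=z$. The number $\prod_\sigma u_\sigma$ is an $N$-th root of $p$, and $\tau_0$ multiplies it by $\zeta$. Hence $\theta(z)(x+\iota x)=\tau_0(\beta)/\beta=\zeta^{km}$. We have shown that
$$\theta(e(\zeta))=\eta'(\zeta)^k.$$

Finally choose $\tau\in\Gal(E)$ with $\kappa(\tau)=e(\zeta)$. Then $\tau^{-1}g$ fixes $u$. By Lemma \ref{fixed} it fixes some $f\in P$, and $gf=\tau f=\eta'(\zeta)^kf$.
\end{proof}

So far $v$ was fixed and $\ell$ varied. We now fix $\ell$ and choose $v$.

\begin{prop}\label{tame}
For large $\ell$ we have $a^{ck}\,\Id\in\ol\Gamma_\ell$ for every $a\in\F_\ell^\times$.
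\end{prop}

\begin{proof}
Fix $\lambda\mid\ell$. Choose $b\in\ol\F_\ell$ with $b^N=a$, and let $\zeta\in\mu_N$ reduce to $b^{\ell-1}$. By Lang's theorem there is $s\in S(\ol\F_\ell)$ with $F_\lambda s=e(\zeta)s$. Then $s^N\in S(\F_\ell)=(O_K/\ell)^\times$.

Consider the prime ideals of $K$ having a generator $\pi$ whose class in $(O_K/\ell)^\times$ equals $s^N$ up to an $N$-th power. They are the primes in one class of a generalized ideal class group of order at most $h_KN^{[K:\Q]}$, where $h_K$ is the class number. Their density is thus bounded below independently of $\ell$ and $a$. By Lemma \ref{regular}(b), if $\ell$ is large, one of them gives a principal pair $(v,\pi)$ with $v$ being $\ell$-regular.

By Remark \ref{reduce} there is $u\in\Pi$ with $F_\lambda u=e(\zeta)u$. Choose $T\ni\gamma_{v,\ell}$. Proposition \ref{recip} and Remark \ref{reduce} give a point $f\in T'(\ol\F_\ell)$ above $\gamma_{v,\ell}$ with $F_\lambda f=\eta'(b^{\ell-1})^kf$. Here $\eta'$ is viewed as a cocharacter of $T'$, and it is defined over $\F_\ell$. So $f\cdot\eta'(b)^{-k}$ lies in $T'(\F_\ell)$. Its image in $T$ is $\gamma_{v,\ell}\,\eta(a)^{-k}=a^{-k}\gamma_{v,\ell}$. By Lemma \ref{tori}(b), $a^{-ck}\gamma_{v,\ell}^c\in\ol\Gamma_\ell$. As $\gamma_{v,\ell}\in\ol\Gamma_\ell$, the assertion follows.
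\end{proof}

\section{The image of inertia}

This section is local. Let $I$ be the inertia group of $\Q_\ell$. The letter $O$ denotes the ring of integers of a finite unramified extension of $\Q_\ell$.

\begin{fact}\label{log}
Let $\ell$ be large in terms of $n$.
\begin{enumerate}
\item[(a)] Let $g\in\GL_n(\Z_\ell)$ be unipotent modulo $\ell$. Then $(g-1)^n\in\ell\Z_\ell[g]$. Consequently $\log g\in(g-1)\Z_\ell[g]$, $g=\exp(\log g)\in\Z_\ell[\log g]$, and $\exp(t\log g)\in O[g]$ for $t\in O$. Modulo $\ell$ these series may be truncated in degree $\ell-1$.
\item[(b)] If $P$ is a closed pro-$\ell$ subgroup of $\GL_n(\Z_\ell)$, then $\log P$ is a $\Z_\ell$-Lie subalgebra of $\mathfrak{gl}_n(\Z_\ell)$. Indeed, $P$ is torsion-free of dimension $<\ell$, hence saturable \cite[Theorem A]{GK}, and Lazard's correspondence applies.
\end{enumerate}
\end{fact}

\begin{fact}{\bf (Fontaine--Laffaille \cite{FL})}\label{FL}
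Let $M$ be a stable lattice in a crystalline representation of $I$ with Hodge--Tate weights in $[-r,r]$, where $2r\le\ell-2$.
\begin{enumerate}
\item[(a)] Every character of $I$ occurring in $(M/\ell M)^{\mathrm{ss}}\otimes\ol\F_\ell$ is a product of the fundamental characters of some level at most $\operatorname{rank}M$, with exponents in $[-r,r]$.
\item[(b)] If all composition factors of a finite quotient of $M$ are trivial, then $I$ acts trivially on that quotient.
\end{enumerate}
\end{fact}

In (b), the quotient comes from a Fontaine--Laffaille module whose filtration jumps only in degree $0$, and such modules correspond to unramified representations.

We need to recognize a Lie lattice inside the associative algebra that it generates. For a module $M$ put $M^{(d)}:=\bigoplus_{i=0}^dM^{\otimes i}$. The Lie algebra $\mathfrak{gl}(M)$ acts on it by derivations.

\begin{lemm}\label{ado}
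For every $n$ there is $d\ge1$ such that the following holds for $\ell$ large in terms of $n$. Let $M=O^n$, and let $\n\subset\mathfrak{gl}(M)$ be an $O$-Lie subalgebra spanned by nilpotent matrices. Let $\mathcal U\subset\End_O(M^{(d)})$ be the unital $O$-algebra generated by $\n$. If $z\in\mathfrak{gl}(M)$ acts on $M^{(d)}$ as an element of $\mathcal U$, then $z\in\n$.
\end{lemm}

\begin{proof}
Put $\delta=n^3$. Choose $d\ge\delta^{n^2}$ so large that
\begin{equation}\label{count}
\binom{d+m}{m}>\binom{\delta d+m-1}{m-1}\qquad\text{for }1\le m\le n^2,
\end{equation}
and let $\ell>2\delta d$. Let $e_1,\dots,e_m$ be a basis of $\n$ consisting of nilpotent matrices. Put
$$\phi(s):=\exp(s_1e_1)\cdots\exp(s_me_m)\in\GL_n(O[s_1,\dots,s_m]).$$
The entries of $\phi$ have degree at most $\delta$, and its differential at $0$ is injective in characteristic zero. Let $\phi_d$ be its action on $M^{(d)}$. Up to units, the coefficients of the polynomial $\phi_d$ are the ordered monomials in the $e_i$. So they span $\mathcal U$.

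We first show that $z\in\n\otimes\Q$. The Zariski closure $H$ of the image of $\phi$, in characteristic zero, is irreducible of dimension $m$ and degree at most $\delta^m\le d$. It is therefore the zero set of polynomials of degree at most $d$. Each of these is given by a linear form on $\End_O(M^{(d)})\otimes\Q$, and this form vanishes on $\mathcal U$. The formal series $\exp(tz)\phi(s)$ acts on $M^{(d)}$ with coefficients in $\mathcal U\otimes\Q$, so it takes values in $H$. Hence its differential at the origin has rank at most $m$, which means that $z\in\n\otimes\Q$.

Suppose that $z\notin\n$. Then some multiple $z_1$ of $z$ lies in $\n\setminus\ell\n$ and acts as an element of $\ell\,\mathcal U$. We have $\partial\phi/\partial s_i=y_i\phi$ with $y_i\in\n[s]$ and $y_i(0)=e_i$. So we can write $z_1=\sum_ic_iy_i$ with $c_i\in O[[s]]$, and some $c_i(0)$ is a unit. The derivation $\partial=\sum_ic_i\,\partial/\partial s_i$ satisfies
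$$\partial\phi_d=z_1\phi_d\in\ell\,\mathcal U[s].$$

Let $\mathcal P$ be the module of polynomials $\psi(\phi_d)$ with $\psi\in\Hom_O(\mathcal U,O)$. It is saturated in $O[s]$, because the coefficients of $\phi_d$ span $\mathcal U$. Its $\Q$-span consists of the polynomials of degree at most $d$ in the entries of $\phi$. As $m$ of these entries are algebraically independent, $\mathcal P$ has rank at least $\binom{d+m}m$. The space $\mathcal P/\ell\mathcal P$ is killed by $\partial$. So the lowest degree forms of its elements, which span a space of the same dimension, are killed by $\sum_ic_i(0)\,\partial/\partial s_i$. They have degree at most $\delta d<\ell$, and are therefore polynomials in $m-1$ fixed linear forms. This contradicts \eqref{count}.
\end{proof}

Let $f=n!$, and let $O_f$ be the ring of integers of the unramified extension of $\Q_\ell$ of degree $f$. Let $\sigma_1,\dots,\sigma_f$ be its automorphisms and $C$ its group of roots of unity. Comparing digits in base $\ell$ shows that
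\begin{equation}\label{digits}
\text{if }\textstyle\prod_j\sigma_j^{a_j}\text{ is trivial on $C$ and all }|a_j|<\ell-1,\text{ then all }a_j=0.
\end{equation}
For a cocharacter $\mu$ of a general linear group, $d\mu$ denotes the endomorphism that acts by $a$ on the space of weight $a$.

\begin{prop}\label{local}
Let $\ell$ be large in terms of $n$ and $k$. Let $\rho:I\to\GL(M)$ be a lattice of rank $n$ in a crystalline representation with Hodge--Tate weights in $[-k,k]$, and let $P$ be the image of wild inertia. There are commuting cocharacters $\mu_1,\dots,\mu_f$ of $\GL(M\otimes O_f)$, with weights in $[-k,k]$, such that
\begin{enumerate}
\item[(a)] the elements $\prod_j\mu_j(\sigma_j\zeta)$ with $\zeta\in C$ form a complement to $P$ in $\rho(I)$;
\item[(b)] $\ell\,d\mu_j\in O_f\otimes\log P$ for every $j$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $O=O_f$ and $M_O=M\otimes O$. Let $\chi:I\to O^\times$ be the Lubin--Tate character. It is surjective and crystalline, and the reductions of the $\sigma_j\chi$ are the fundamental characters of level $f$. Let $\tilde\Gamma$ be the image of $(\rho,\chi)$, and let $\tilde P$ be the kernel of $\chi\bmod\ell$ on $\tilde\Gamma$. By Fact \ref{FL}(a), $\tilde P$ is pro-$\ell$, and it projects onto $P$. By the Schur--Zassenhaus theorem it has a complement, which we identify with $C$ by means of $\chi$.

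By Fact \ref{FL}(a) and \eqref{digits} there is a unique grading $M_O=\bigoplus_aM_a$, with $a\in\Z^f\cap[-k,k]^f$, such that $C$ acts on $M_a$ by $\prod_j\sigma_j^{a_j}$. Let $\mu_j$ have weight $a_j$ on $M_a$, and put $\tau(u):=\prod_j\mu_j(\sigma_ju)$ for $u\in O^\times$. Then (a) holds.

Identify $O\otimes O$ with $O^f$ by the $\sigma_j$. By Fact \ref{log}(b),
$$L:=O\otimes\log\tilde P\subset\mathfrak{gl}(M_O)\oplus O^f$$
is a Lie subalgebra. It projects onto $O\otimes\log P$ and onto $\ell O^f$. It is stable under $C$, so by \eqref{digits} it is $\Z^f$-graded. Put
$$\n:=\sum_{a\ne0}\big(L_a+[L_a,L_{-a}]\big).$$
This is a graded ideal of $L$ contained in $\mathfrak{gl}(M_O)$. It is spanned by nilpotent matrices. Indeed, homogeneous elements of non-zero degree are nilpotent, and for $x\in L_a$, $y\in L_{-a}$ the nilpotent element $\exp(\operatorname{ad}x)y$ differs from $[x,y]$ by a sum of such elements of $\n$.

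For $y=(y_0,(s_j))\in L$ put $y':=y_0-\sum_js_j\,d\mu_j$. It suffices to prove that $y'\in\n$ for all $y\in L$. For then $\sum_js_j\,d\mu_j=y_0-y'$ lies in $O\otimes\log P$ for every $(s_j)\in\ell O^f$, which is (b).

Take $d$ as in Lemma \ref{ado}. Let $\mathcal U\subset\mathcal E\subset\End_O(M_O^{(d)})$ be the unital $O$-algebras generated by $\n$ and by all the $y'$, respectively. Both are graded. We have $[y',\n]\subset\n$, so $J:=\n\,\mathcal E$ is a graded two-sided ideal of $\mathcal E$. The quotient $\mathcal E/J$ is concentrated in degree $0$.

Let $g\in I$ act on $\End_O(M_O^{(d)})$ by
$$e\mapsto\rho(g)\,e\,\tau(\chi(g))^{-1}.$$
This is a lattice in a crystalline representation with Hodge--Tate weights in $[-2dk,2dk]$, and its rank depends only on $n$. The corresponding action of $y\in L$ is
$$y\cdot e=y'e+\sum_js_j[d\mu_j,e].$$
So $\mathcal E$ and $J$ are stable under $L$ and $C$, and hence under $I$ by Fact \ref{log}(a). The group $C$ acts trivially on $\mathcal E/J$, and $\tilde P$ is pro-$\ell$. Thus the finite quotients of $\mathcal E/J$ have trivial composition factors. By Fact \ref{FL}(b), $I$ acts trivially on $\mathcal E/J$. Therefore $L$ acts on it by zero, and $y'=y\cdot1\in J$.

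It follows that $\mathcal E=O+\n\,\mathcal E$, and by iteration $\mathcal E=\mathcal U+\n^i\mathcal E$ for all $i$. As $P$ is pro-$\ell$, the elements of $\n$ are strictly triangular modulo $\ell$ in a suitable basis. So $\n^i\mathcal E$ tends to $0$, and $\mathcal E=\mathcal U$. Lemma \ref{ado} now gives $y'\in\n$.
\end{proof}

\section{Proof of the main results}

We return to the setting of Section \ref{prelim}.

\begin{prop}\label{wild}
For large $\ell$ the group $\Gamma_\ell$ contains $(1+\ell\Z_\ell)\,\Id$.
\end{prop}

\begin{proof}
For large $\ell$ the places above $\ell$ are unramified in $K$ and of good reduction. So $V_\ell$ is crystalline there, with Hodge--Tate weights in $[-k,k]$ \cite{Fa}. Apply Proposition \ref{local} to $M_\ell$ and every inertia group above $\ell$, and call the resulting cocharacters inertial. Put $\Gamma_\ell(1):=\Gamma_\ell\cap(1+\ell\End(M_\ell))$.

For an unramified $O\supset O_f$ put $\mathcal L:=O\otimes\log\Gamma_\ell(1)$. Let $\mathcal N$ be the compact group of those elements of $\GL(M_\ell\otimes O)$ which normalize $\mathcal L$ and preserve the chosen composition series modulo $\ell$. It contains $\Gamma_\ell$, and the natural map $\gr:\mathcal N\to\GL(\ol V_\ell\otimes O)$ has pro-$\ell$ kernel. Call a cocharacter $\mu$ good if its weights lie in $[-k,k]$, $\mu(O^\times)\subset\mathcal N$ and $\ell\,d\mu\in\mathcal L$. A good $\mu$ induces a cocharacter $\gr\,\mu$ of $\GL(\ol V_\ell\otimes O)$. Conjugates of good cocharacters under $\mathcal N$ are good.

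\smallskip\noindent
{\em Step 1: inertial cocharacters $\mu_j$ are good, and $\gr\,\mu_j$ factors through $\ol G_\ell$.} The group $C$ acts through $\Gamma_\ell$. So by \eqref{digits} both $\mathcal L$ and the composition series are graded, and $\mu_j(O^\times)\subset\mathcal N$. Moreover $\log P\cap\ell\End(M_\ell)\subset\log\Gamma_\ell(1)$, so $\ell\,d\mu_j\in\mathcal L$ by Proposition \ref{local}(b).

The image of the cyclic group $C$ in $\ol\Gamma_\ell$ lies in a maximal torus of $\ol G_\ell$. Its weights $x_1,\dots,x_n$ restrict to $C$ as $\prod_j\sigma_j^{a_{ij}}$ with $|a_{ij}|\le k$. If $b\in\mathcal B$ is a relation among the $x_i$, then $\sum_ib_ia_{ij}=0$ for all $j$ by \eqref{digits}. Hence $x_i\mapsto a_{ij}$ defines a cocharacter of that torus, and it equals $\gr\,\mu_j$.

\smallskip\noindent
{\em Step 2: a relation modulo $\ell$.} Fix $v_0\in\mathcal V$. Choose $T\ni\gamma_{v_0,\ell}$ and identify $X^*(T)$ with $\Phi_{v_0}$ by Lemma \ref{regular}(a). Let $\mathcal S\subset X_*(T)$ be the set of cocharacters that are conjugate under $\ol G_\ell(\ol\F_\ell)$ to $\gr\,\mu$ for an inertial $\mu$. It is stable under the Weyl group $W$. The weights of its elements are bounded and $W$ preserves the marking, so there are only finitely many possibilities for the pair $(\mathcal S,W)$.

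We claim that $\eta\in\Q\mathcal S$ for large $\ell$. Otherwise, averaging over $W$ gives a $W$-invariant $x\ne0$ in $X^*(T)$ annihilating $\mathcal S$, and we can take $x$ from a finite set independent of $\ell$. It extends to a character of $\ol G_\ell$ over $\ol\F_\ell$. The character $x\circ\ol\rho_\ell$ is unramified above $\ell$ by Proposition \ref{local}(a), and elsewhere by Fact \ref{facts}(a),(b). So $[x]^{h_K}\equiv1\bmod\lambda$. Since $\Phi_{v_0}$ is torsion-free, $[x]^{h_K}\neq1$, and the congruence fails for large $\ell$. This proves the claim. Thus
$$m\eta=\sum_in_iy_i\qquad\text{with }y_i\in\mathcal S,\ n_i\in\Z,$$
where $m\ge1$ is bounded, and hence prime to $\ell$.

\smallskip\noindent
{\em Step 3: lifting the relation.} An element $\ol g\in\ol\Gamma_\ell$ of order $\ell$ lifts to an element $g\in\Gamma_\ell$ that is unipotent modulo $\ell$. By Fact \ref{log}(a), applied to $g$ and to $\operatorname{Ad}g$, the element $\exp(t\log g)$ lies in $\mathcal N$ for $t\in O$, and it lifts $\exp(t\log\ol g)$. By Fact \ref{facts}(c), any given finite subset of $\ol G_\ell^\der(\ol\F_\ell)$ therefore lies in $\gr(\mathcal N)$ once $O$ is large enough. So for suitable $O$ we have $y_i=\gr\,\nu_i$ with $\nu_i$ good.

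Let $\omega\in\Z_\ell^\times$ have order $\ell-1$. The $y_i(\omega)$ generate an abelian group of order prime to $\ell$. Apply the Schur--Zassenhaus theorem to its preimage in $\mathcal N$. After conjugating each $\nu_i$ by an element of $\ker(\gr)$, all $\nu_i(\omega)$ lie in one complement to $\ker(\gr)$, so they commute. The weight spaces of $\nu_i$ are the eigenspaces of $\nu_i(\omega)$. Hence the $\nu_i$ commute.

The cocharacter $\sum_in_i\nu_i$ has the single weight $m$ on $\ol V_\ell\otimes O$, and therefore also on $M_\ell\otimes O$. Thus $m\ell\,\Id=\sum_in_i\,\ell\,d\nu_i\in\mathcal L$. It follows that $\ell\Z_\ell\,\Id\subset\log\Gamma_\ell(1)$, as required.
\end{proof}

\begin{coro}\label{single}
For large $\ell$ we have $a^{ck}\,\Id\in\Gamma_\ell$ for every $a\in\Z_\ell^\times$.
\end{coro}

\begin{proof}
By Proposition \ref{wild} we may assume that $a^{\ell-1}=1$. By Proposition \ref{tame}, the reduction of $a^{ck}\,\Id$ lies in $\ol\Gamma_\ell$. It lifts to an element of $\Gamma_\ell$ of finite order prime to $\ell$. All eigenvalues of this element are roots of unity of order prime to $\ell$ congruent to $a^{ck}$. So it equals $a^{ck}\,\Id$.
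\end{proof}

\begin{thm}\label{main}
Let $X$ be a smooth projective geometrically connected variety over a finitely generated field $K$ of characteristic zero. Put $c_X=1$ in the situation of Theorem \ref{thmB}(a), $c_X=2$ in the remaining cases of Theorem \ref{thmB}(b), and $c_X=60$ otherwise.
\begin{enumerate}
\item[(a)] For large $\ell$ we have $w(a^{c_X})\in\Gamma_{X,\ell}$ for all $a\in\Z_\ell^\times$.
\item[(b)] There is an open subgroup $U\subset\hat\Z^\times$ with $w(a^{c_X})\in\Gamma_X$ for all $a\in U$.
\end{enumerate}
\end{thm}

\begin{proof}
Spread $X$ out to a smooth projective family over a smooth $\Q$-variety with function field $K$. The Galois images of the fibre over a closed point are subgroups of those of $X$. So we may assume that $K$ is a number field, and we may enlarge it.

The characters of $G_X$ give Hodge--Tate characters of an open subgroup of $\Gal(K)$. These are locally algebraic \cite[Chapter III]{S1}. Hence there is an Abelian variety $B\ne0$ of CM type such that, after enlarging $K$, each of them is a product of integral powers of characters occurring in $H^1(B_{\ol K},\ol\Q_{\ell_1})$ \cite[\S6]{FM}. Let $k=2j+1$ be an odd integer greater than $2\dim X$, and put
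$$Z:=X\times B\times\mathbb P^k.$$
By the K\"unneth formula, $V_\ell=H^k(Z_{\ol K},\Q_\ell)$ is a sum of tensor products of the $H^i(X)$ with representations built from $H^1(B)$. Among its summands are
\begin{equation}\label{summands}
H^i(X)\big(\tfrac{i-k}2\big)\ \ (i\text{ odd}),\qquad H^i(X)\otimes H^1(B)\big(\tfrac{i+1-k}2\big)\ \ (i\text{ even}).
\end{equation}

We check (CM) for the summand $V^0_\ell=H^1(B)(-j)$. The group $G^\circ$ is a quotient of the connected reductive monodromy group of $H_{\ell_1}(X)\oplus H^1(B)$, whose derived group is $G_X^\der$. So every character of $G^\circ$ is a combination of characters of $G_X$ and of weights on $H^1(B)$. By the choice of $B$, the latter suffice. A polarization of $B$ shows that the character of $\Q_{\ell_1}(-k)$ is a sum of two weights on $V^0_{\ell_1}$. Thus the weights on $V_{\ell_1}^0$ and on $H^1(B)$ have the same $\Q$-span, and (CM) holds.

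Next, $c=c(\Delta)$ divides $c_X$. This is clear if $c_X=60$. By \eqref{summands}, $G^\der$ has the same set of weights as $G_X^\der$. So the Weyl group of $\Delta$ is a reflection subgroup of full rank in $W_X$. A Weyl group without exceptional factors has no reflection subgroup of exceptional type, which gives the case $c_X=2$. A Weyl group of type $A$ has no proper reflection subgroup of full rank, and a root system with Weyl group of type $A_m$, $m\ge2$, has type $A_m$. This gives the case $c_X=1$.

Let $\ell$ be large and $a\in\Z_\ell^\times$. By Corollary \ref{single}, some $g\in\Gal(K)$ acts on $V_\ell$ by the scalar $a^{c_Xk}$. It then acts on $H^1(B)$ by a scalar $u$, and on $\Q_\ell(-1)$ by $u^2$ because of the polarization. Looking at $V_\ell^0$ we get $u^k=a^{c_Xk}$. By \eqref{summands}, $g$ acts on $H_\ell(X)$ as $w(u)$. So $g^k$ acts as $w(a^{c_X})^k$. The same argument applies with $k+2$ in place of $k$. As $k$ and $k+2$ are coprime, $w(a^{c_X})\in\Gamma_{X,\ell}$. This proves (a).

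By Serre's independence theorem \cite[Th\'eor\`eme 1 and \S3.2]{S4}, we have $\Gamma_X=\prod_\ell\Gamma_{X,\ell}$ after a finite extension of $K$. Over that extension, apply (a) to the large primes and Theorem \ref{bog} to the finitely many others. This proves (b).
\end{proof}

\begin{coro}\label{typeA}
If $K$ is a number field and all geometric simple factors of $G_X$ have type $A_m$ with $m=6$ or $m\ge9$, then Conjecture \ref{conj} holds for $X$.
\end{coro}

\begin{proof}
Each irreducible factor $W_0$ of $W_X$ contains a reflection subgroup of full rank whose factors have the stated types. In types $B$ and $D$, the factors of such a subgroup have type $B$, $D$, $A_1$ or $A_3$. If $W_0$ were exceptional, then its rank would be at most $8$, so the subgroup would be $A_6$ and $W_0$ would be $E_6$. But the order of the Weyl group of $E_6$ is prime to $7$. So $W_0$ has type $A_m$ with $m\ge6$, and $c_X=1$.
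\end{proof}

\begin{rema}
The exponent enters only through Lemma \ref{bds}. The reciprocity law controls Frobenius elements modulo $\Z\Delta$, whereas $\ol\Gamma_\ell$ is only known to contain the part coming from the coroots of $\ol G_\ell$. Our argument gives no information on the quotient of these two lattices.
\end{rema}

\section{Splittings of the weight filtration}

\begin{coro}\label{mixed}
Let $X$ be a separated scheme of finite type over a finitely generated field $K$ of characteristic zero. For large $\ell$ there is a splitting $\bigoplus_jU_j$ of the weight filtration of $H:=\bigoplus_iH^i_c(X_{\ol K},\Q_\ell)$ such that, for every $a\in\Z_\ell^\times$, some element of $\Gal(K)$ acts on each $U_j$ by $a^{60j}$.
\end{coro}

\begin{proof}
By the weight spectral sequence \cite{GS} there are finitely many smooth projective varieties $X_s$, independent of $\ell$, such that the graded piece of $H$ of weight $j$ is a subquotient of $\bigoplus_sH^j(X_{s,\ol K},\Q_\ell)$. After enlarging $K$ we may take them geometrically connected. Let $\ell$ be large, and let $b$ be a topological generator of $(\Z_\ell^\times)^{60}$. Theorem \ref{main} for $\prod_sX_s$ gives $g\in\Gal(K)$ acting by $b^j$ on the graded piece of weight $j$. The numbers $b^j$ are distinct. So $g$ is diagonalizable on $H$, and its eigenspaces $U_j$ split the weight filtration. The closed subgroup generated by $g$ contains the required elements.
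\end{proof}

\end{document}
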